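\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\GG}{\mathbf G}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ot}{\otimes}
\newcommand{\pf}{\noindent{\bf Proof}\hspace*{5mm}}
\newcommand{\epf}{\hfill$\Box$\medskip}

\title{The Jones problem over local fields\\ via the Frattini subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Wassermann, all ergodic actions of $SU(2)$ on von Neumann
algebras are of type I. We give a necessary and sufficient condition for a
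second countable compact group to have this property. For profinite groups the
only obstruction is an irreducible infinite tensor product of projective
representations of a closed subgroup. We also solve the non-archimedean form of
the Jones problem: a compact open subgroup of a semisimple group over a
non-archimedean local field acts ergodically on the hyperfinite ${\rm II}_1$
factor iff the universal covering of the semisimple group is inseparable. A
pro-$p$ group has such an action iff it is not finitely generated. As a
consequence we obtain all ergodic actions of all compact $p$-adic Lie groups.
\end{abstract}

\section{Introduction}

Let $G$ be a compact group\footnote{Compact groups are assumed to be second
countable, subgroups to be closed, and actions to be continuous. Finite
generation is meant in the topological sense. A projective representation is a
continuous homomorphism to $PU(V)$ with $\dim V<\infty$.} acting on a von
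Neumann algebra $M$. The action is called {\em ergodic} if $M^G=\C$. The
commutative examples are the algebras $L^\infty(G/H)$, where $H$ is a subgroup.
More generally, an irreducible projective representation $V$ of $H$ defines a
homogeneous bundle of matrix algebras over $G/H$, and $G$ acts ergodically on
its algebra of sections
\begin{equation}
\Ind_H^G\End V=\bigl(L^\infty(G)\ot\End V\bigr)^H. \label{ind}
\end{equation}
These are all the ergodic actions on algebras of type I (cf.\ \cite{W1}).

H{\o}egh-Krohn, Landstad and St{\o}rmer \cite{HLS} proved that an algebra
carrying an ergodic action is finite and injective. If it is an infinite
dimensional factor, it is therefore the hyperfinite ${\rm II}_1$ factor $R$.
Two questions arise from this theorem.
\begin{enumerate}
\item[{\bf A.}] For which compact groups are all ergodic actions of the form
\eqref{ind}?
\item[{\bf B.}] Which compact groups act ergodically on $R$?
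\end{enumerate}
For compact simple groups the second question is usually called the Jones
problem.

Our purpose is to answer the first question for all compact groups, and the
second one for semisimple groups over non-archimedean local fields.

Let us recall the closest earlier work. Ergodic actions of abelian groups were
classified in \cite{AH,OPT} by means of bicharacters of the dual group. The
general theory and the actions of full multiplicity were treated by Wassermann
in \cite{W1,W2}. In \cite{W3} he proved that $SU(2)$ has only the actions
\eqref{ind}. This cannot extend to $SU(3)$, since one can induce an action on
$R$ from a maximal torus. Among profinite groups there is the folklore example
of an infinite product of finite groups acting on an infinite tensor product of
matrix algebras. We are not aware of an earlier answer to either question for
groups such as $SL_n(\Z_p)$ or $SL_n(\F_q[[t]])$.

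Our answer to question A is the following (Theorem~\ref{thm-type}). If the
identity component $G^0$ is non-trivial, then all ergodic actions are of type I
iff $G^0$ has finite index and rank one. Given the theorems of Wassermann and
Zelmanov \cite{Z}, this case is short. If $G$ is profinite, then an ergodic
action of type II exists iff some subgroup has projective representations
$V_1,V_2,\dots$ of dimension greater than one such that all the products
$V_1\ot\dots\ot V_n$ are irreducible. Thus the question is reduced to the
representation theory of finite groups. For groups with an open pro-$p$
subgroup it has a purely group theoretic answer: all ergodic actions are of
type I iff all subgroups are finitely generated. In particular, Wassermann's
theorem holds for every compact $p$-adic Lie group, whatever its rank.

Our main statement on question B is that a finitely generated group with an
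open pro-$p$ subgroup does not act ergodically on $R$
(Theorem~\ref{thm-frattini}). With a result of Barnea and Larsen \cite{BL}, this
settles the Jones problem over all non-archimedean local fields
(Theorem~\ref{thm-local}). The answer depends on the isogeny type. For instance,
$SL_n(\F_q[[t]])$ never acts ergodically on $R$, while $PGL_n(\F_q[[t]])$ does
iff the characteristic divides $n$.

Both proofs use the minimal central projections of the finite dimensional
algebras $M^N$, where $N$ is an open normal subgroup. Cutting $M$ by such a
projection splits off a matrix algebra, as in Clifford theory. The price is that
$G$ is replaced by the stabilizer $H$ of the projection. If $M$ is a factor and
$N$ is small, then $H$ maps onto any prescribed finite quotient of $G$. For a
finitely generated pro-$p$ group the quotient by the Frattini subgroup is
finite, and this forces $H=G$.

We also answer question B for pronilpotent groups and for profinite groups with
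no open prosolvable subgroup. We do not answer it for all profinite groups, and
we do not consider it for connected groups.

The plan is as follows. Section 2 describes the algebras $M^N$ and the
corresponding corners of $M$. In Section 3 we recall two constructions of
ergodic actions on $R$. Question A is treated in Section 4 and question B in
Section 5. The Appendix contains an example showing that the passage to a
subgroup in Theorem~\ref{thm-type} cannot be avoided, even for groups which act
ergodically on $R$.

\section{Ergodic actions and their finite dimensional parts}

Let $\alpha$ be an ergodic action of a compact group $G$ on $M$. According to
\cite{HLS}, the algebra $M$ is finite, and an irreducible representation $\pi$
of $G$ occurs in it at most $\dim\pi$ times. Hence $\dim M^N\le[G:N]$ for every
open normal subgroup $N$. The central projection which cuts out the type I part
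of $M$ is invariant. So $M$ is either of type I or of type ${\rm II}_1$, and we
call this the {\em type} of the action. A non-zero corner of $M$ has the same
type as $M$.

If a subgroup $H$ acts ergodically on $M_1$, then $G$ acts ergodically on
\begin{equation}
\Ind_H^G M_1=\bigl(L^\infty(G)\,\bar\ot\,M_1\bigr)^H
\cong L^\infty(G/H)\,\bar\ot\,M_1 , \label{induced}
\end{equation}
and the two actions have the same type.

If $G$ is profinite, the averages of $x\in M$ over smaller and smaller open
normal subgroups converge weakly to $x$. So in this case the union of the
algebras $M^N$ is weakly dense in $M$.

\begin{proposition}\label{corner}
Let a compact group $G$ act ergodically on $M$, and let $N$ be an open normal
subgroup. Then $G$ is transitive on the minimal central projections of $M^N$.
Let $z$ be one of them and let $H\supset N$ be its stabilizer. Then
\begin{enumerate}
\item[{\bf i)}] $zM^N=\End V$ for an irreducible projective representation $V$
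of $H/N$, and $M^N\cong\Ind_H^G\End V$;
\item[{\bf ii)}] there is an $H$-equivariant decomposition
\begin{equation}
zMz=\End V\ot M_1,\qquad M_1^N=\C, \label{split}
\end{equation}
and $M_1$ has the same type as $M$.
\end{enumerate}
\end{proposition}

\pf The sum of an orbit of minimal central projections is invariant, so it
equals $1$. This proves transitivity and shows that $M^N$ is induced from the
matrix algebra $zM^N$. If $x\in zM^N$ is fixed by $H$, then
$\sum_{g\in G/H}\alpha_g(x)$ is a scalar. Multiplying by $z$ we get $x\in\C z$.
This proves i).

Let $M_1$ be the commutant of the unital matrix subalgebra $zM^N$ in $zMz$. It
is $H$-invariant, and $zMz=zM^N\ot M_1$. An $N$-fixed element of $M_1$ belongs
to $zM^N$ and commutes with it, so it is a multiple of $z$. Finally, $M_1$ is
isomorphic to a non-zero corner of $M$. \epf

For a factor we can say more.

\begin{proposition}\label{transitive}
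Let a profinite group $G$ act ergodically on a factor $M$, and let $L$ be an
open normal subgroup. Then there is an open normal subgroup $N\subset L$ of $G$
such that $L$ is transitive on the minimal central projections of $M^N$. In the
notation of Proposition~\ref{corner} this means that $HL=G$.
\end{proposition}

\pf For $N\subset L$ the $L$-fixed part of the center of $M^N$ is
$M^L\cap(M^N)'$. These subspaces of the finite dimensional space $M^L$ decrease
as $N$ decreases. By density their intersection is $M^L\cap M'=\C$. So one of
them equals $\C$. \epf

\section{Classical constructions: tori and tensor products}

In this section we describe the actions on $R$ which will be used below.

Let $\Gamma$ be a countably infinite abelian group with a non-degenerate
alternating bicharacter $\beta$. The corresponding twisted group von Neumann
algebra is generated by unitaries $w_x$, $x\in\Gamma$, such that
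\begin{equation}
w_xw_y\in\T\, w_{x+y},\qquad w_xw_y=\beta(x,y)\,w_yw_x. \label{torus}
\end{equation}
It is isomorphic to $R$, and the dual group $\widehat\Gamma$ acts on it
ergodically by $w_x\mapsto\chi(x)w_x$ (see \cite{OPT}). We call these actions
{\em toral}. The case $\Gamma=\Z^2$ is the action of $\T^2$ on an irrational
rotation algebra.

Conversely, let an abelian compact group act ergodically on $M$. If $u,v$ are
eigenvectors with the same character, then $u^*v$ and $vu^*$ are scalars. So
every non-zero eigenspace is spanned by a unitary, the characters which occur
form a group, and relations of the form \eqref{torus} hold. Suppose that every
finitely generated group of characters is cyclic. Then any two of these
unitaries are proportional to powers of a third one, and $M$ is commutative.
This applies to procyclic groups and to inverse limits of circles.

For the second construction let $V_1,V_2,\dots$ be projective representations
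of a compact group $K$ such that
\begin{equation}
\dim V_n\ge2,\qquad V_1\ot\dots\ot V_n\ \mbox{ is irreducible for all } n.
\label{product}
\end{equation}
Then $K$ acts on the tracial infinite tensor product $\bigotimes_n\End V_n=R$.
The conditional expectations onto the finite products are equivariant, so the
action is ergodic. We say that $K$ is a group {\em of product type} if it has a
sequence \eqref{product}.

Let $C_p$ denote the cyclic group of prime order $p$. The group $C_p^2$ has an
irreducible projective representation of dimension $p$. Hence every group with
a quotient $\prod_{n\in\N} C_{p_n}^2$ is of product type. The primes $p_n$ may
coincide. In particular, this covers
\begin{enumerate}
\item[{\bf a)}] a pro-$p$ group $P$ which is not finitely generated;
\item[{\bf b)}] an infinite compact abelian group $B$ of finite exponent.
\end{enumerate}
Indeed, let $\Phi(P)$ be the Frattini subgroup of $P$, that is, the
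intersection of its maximal open subgroups. The quotient $P/\Phi(P)$ is
elementary abelian, and it is finite iff $P$ is finitely generated
\cite[Chapter 1]{DDMS}. In case b) the quotient $B/B^p$ is infinite for some
prime $p$. So in both cases there is a quotient $C_p^{\N}$.

There is a simple way to verify \eqref{product}. Suppose that for every
$n\ge0$ we have a subgroup $K_n\subset K$ such that
\begin{equation}
K_n \mbox{ is trivial on } \End V_1,\dots,\End V_n
\mbox{ and irreducible on } V_{n+1}. \label{chain}
\end{equation}
By taking the invariants of $K_n$ first, we find
$$
\bigl(\End V_1\ot\dots\ot\End V_{n+1}\bigr)^K
=\bigl(\End V_1\ot\dots\ot\End V_n\bigr)^K\ot1.
$$
By induction all the products are irreducible. This is the argument behind
Gallagher's theorem in character theory.

\begin{proposition}\label{producttype}
A profinite group $K$ is of product type iff for every open normal subgroup $N$
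there is a projective representation of $K$ of dimension greater than one whose
restriction to $N$ is irreducible.
\end{proposition}

\pf Assume \eqref{product}. The algebra $R^N$ is finite dimensional and
contains all finite tensor products of the algebras $(\End V_n)^N$. So
$(\End V_n)^N=\C$ for almost all $n$.

Conversely, put $K_0=K$. Given an open normal subgroup $K_n$, choose $V_{n+1}$
of dimension greater than one which is irreducible on $K_n$. Let $K_{n+1}$ be
the intersection of $K_n$ with the kernel of the action on $\End V_{n+1}$. It is
open, because $PU(V_{n+1})$ has no small subgroups. Then \eqref{chain} holds.
\epf

\section{Groups with type I actions only}

We define the {\em rank} of a connected compact group as the supremum of the
ranks of its Lie quotients. Such a group is the inverse limit of these
quotients. So the groups of rank one are $SU(2)$, $SO(3)$ and the inverse
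limits of circles.

\begin{theorem}\label{thm-type}
All ergodic actions of a compact group $G$ are of type I iff one of the
following conditions holds:
\begin{enumerate}
\item[{\bf i)}] $G^0$ has rank one and finite index in $G$;
\item[{\bf ii)}] $G$ is profinite and has no subgroup of product type.
\end{enumerate}
In all other cases some subgroup of $G$ is of product type or has a quotient
with a toral action on $R$.
\end{theorem}

\begin{remark}
By Proposition~\ref{producttype}, condition ii) refers only to projective
representations of finite quotients of subgroups of $G$. The theorem says that
the two constructions of Section 3 detect the existence of an action of type
II. It does not say that every such action is obtained from them.
\end{remark}

\pf We begin with the profinite case. If $G$ has a subgroup of product type,
then \eqref{induced} gives an action of type II. Conversely, let $G$ act
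ergodically on an algebra $M$ of type ${\rm II}_1$. We construct decreasing
sequences of open subgroups $H_n$ and of open normal subgroups $N_n$ of $G$,
with $N_n\subset H_n$, together with actions of $H_n$ on algebras $M_n$ of type
${\rm II}_1$ such that
$$
M_n^{N_n}=\C.
$$
We start with $H_0=N_0=G$ and $M_0=M$.

Suppose that $H_n$, $N_n$, $M_n$ are given. Since $M_n$ is not commutative,
there is an open normal subgroup $N_{n+1}\subset N_n$ of $G$ for which
$M_n^{N_{n+1}}$ is not commutative. Let $z$ be a minimal central projection of
this algebra and let $H_{n+1}$ be its stabilizer in $H_n$.
Proposition~\ref{corner} gives an $H_{n+1}$-equivariant decomposition
$$
zM_nz=\End V_{n+1}\ot M_{n+1},\qquad M_{n+1}^{N_{n+1}}=\C,
$$
with $M_{n+1}$ of type ${\rm II}_1$. The group $N_{n+1}$ is trivial on
$\End V_{n+1}$. All blocks of $M_n^{N_{n+1}}$ are isomorphic, so
$\dim V_{n+1}\ge2$.

The group $N_n$ acts ergodically on $M_n$ too. Applying
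Proposition~\ref{corner} to this action, with the same $z$, we obtain
\begin{equation}
H_{n+1}N_n=H_n,\qquad H_{n+1}\cap N_n\ \mbox{ is irreducible on } V_{n+1}.
\label{step}
\end{equation}

Now put $K=\bigcap_nH_n$ and $K_n=K\cap N_n$. It follows from \eqref{step} by
induction on $m$ that $H_mN_n=H_n$ for all $m\ge n$. So for $h\in H_n$ the
compact sets $hN_n\cap H_m$ are non-empty and nested. Hence $KN_n=H_n$ for all
$n$, and
$$
K_nN_{n+1}=KN_{n+1}\cap N_n=H_{n+1}\cap N_n .
$$
Since $N_{n+1}$ is trivial on $\End V_{n+1}$, we conclude from \eqref{step}
that $K_n$ is irreducible on $V_{n+1}$. It is trivial on $\End V_j$ for
$j\le n$, because $K_n\subset N_j$. Thus \eqref{chain} holds and $K$ is of
product type.

Let us pass to the case $G^0\ne1$. Assume i) and let $G$ act ergodically on
$M$. Proposition~\ref{corner} with $N=G^0$ gives an ergodic action of $G^0$ on
an algebra $M_1$ of the same type as $M$. If $G^0$ is $SU(2)$ or $SO(3)$, then
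$M_1$ is of type I by \cite{W3}. If $G^0$ is an inverse limit of circles, then
$M_1$ is commutative by Section 3.

If the rank of $G^0$ is at least two, then some subgroup has the quotient
$\T^2$, which has a toral action on $R$.

It remains to consider the case where $G^0\ne1$ and $G/G^0$ is infinite. Choose
a Lie quotient $\pi:G\to S$ with $S^0=\pi(G^0)\ne1$. The subgroup
$G_1=\pi^{-1}(S^0)$ is open. The homomorphism
$$
G_1\to S^0\times(G_1/G^0)
$$
is onto, since its image contains $S^0\times1$ and projects onto the second
factor. By Zelmanov's theorem \cite{Z}, every infinite compact group has an
infinite abelian subgroup. So some subgroup of $G$ has a quotient $\T\times B$,
where $B$ is infinite, abelian and profinite.

If $B$ is a torsion group, it has finite exponent by the Baire theorem, and we
are in case b) of Section 3. Otherwise we may assume that $B$ is generated by
an element $b$ of infinite order. On the dual group $\Z\times\widehat B$ of
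$\T\times B$ consider the alternating bicharacter
$$
\beta\bigl((n,\chi),(n',\chi')\bigr)=\chi'(b)^n\,\chi(b)^{-n'}.
$$
An element $(n,\chi)$ of its radical satisfies $\chi(b)=1$ and $b^n=1$, so it
is trivial. Hence $\T\times B$ has a toral action on $R$.

In each of these cases induction to $G$ gives an action of type II. \epf

\section{Actions on factors and groups over local fields}

We turn to question B. A profinite group is called {\em virtually pro-$p$} if
it has an open pro-$p$ subgroup.

\begin{theorem}\label{thm-frattini}
Let $G$ be a finitely generated virtually pro-$p$ group acting ergodically on a
factor $M$. Then $M$ is finite dimensional.
\end{theorem}

\pf We need a property of nilpotent groups which does not involve finite
generation.

\begin{proposition}\label{nilpotent}
Let a pro-$p$ group $P$ act on a von Neumann algebra $A$. If $A^{\Phi(P)}=\C$,
then $A=\C$.
\end{proposition}

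\pf The action is ergodic. Suppose that $A\ne\C$. Then $A^N\ne\C$ for some open
normal subgroup $N$. Choose normal subgroups
$$
P=P_0\supset P_1\supset\dots\supset P_r=N
$$
such that each $P_{i-1}/P_i$ has order $p$ and is central in $P/P_i$. Let $i$ be
the least index with $A^{P_i}\ne\C$. Then $i\ge1$, and the cyclic group
$C=P_{i-1}/P_i$ acts ergodically on $A^{P_i}$.

Some non-trivial character of $C$ occurs in $A^{P_i}$. Its eigenspace is
spanned by a unitary $u$ (see Section 3). Since $C$ is central, $P$ preserves
this eigenspace, so
$$
\alpha_g(u)=\chi(g)\,u,\qquad g\in P,
$$
for a non-trivial character $\chi$ of $P$. The element $u^p$ is fixed by $C$,
hence scalar, and so $\chi^p=1$. Thus $\ker\chi$ has index $p$ and contains
$\Phi(P)$. We have found a non-scalar element $u$ of $A^{\Phi(P)}$, which is a
contradiction. \epf

We can now prove the theorem. Let $P$ be an open normal pro-$p$ subgroup of
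$G$. It is finitely generated, so $L=\Phi(P)$ is open and normal in $G$. Choose
$N\subset L$ as in Proposition~\ref{transitive}. Let $z$ be a minimal central
projection of $M^N$ and let $H$ be its stabilizer. Then $HL=G$, and therefore
$$
(H\cap P)\,\Phi(P)=P.
$$
So $H\cap P$ lies in no maximal open subgroup of $P$, that is, $H\supset P$.
Consequently $H=HL=G$ and $z=1$.

Now \eqref{split} is a $G$-equivariant decomposition
$$
M=M^N\ot M_1,\qquad M_1^N=\C.
$$
Since $N\subset\Phi(P)$, we have $M_1^{\Phi(P)}=\C$. By
Proposition~\ref{nilpotent} we get $M_1=\C$, and so $M=M^N$. \epf

\begin{corollary}\label{padic}
All ergodic actions of a virtually pro-$p$ group $G$ are of type I iff all its
subgroups are finitely generated. In particular, every ergodic action of a
compact $p$-adic Lie group is of the form \eqref{ind}.
\end{corollary}

\pf If all subgroups are finitely generated, then none of them acts ergodically
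on $R$ by Theorem~\ref{thm-frattini}. So condition ii) of
Theorem~\ref{thm-type} holds. If a subgroup is not finitely generated, then
neither is an open pro-$p$ subgroup of it, and we are in case a) of Section 3.
Finally, a compact $p$-adic Lie group has an open pro-$p$ subgroup all of whose
subgroups are finitely generated \cite[Chapter 8]{DDMS}. \epf

\begin{remark}
Suppose that the action \eqref{ind} of a profinite group has full multiplicity,
that is, $\dim M^N=[G:N]$ for all open normal $N$. Since
$$
\dim M^N=[G:HN]\,\dim(\End V)^{H\cap N},
$$
we get $[H:H\cap N]\le(\dim V)^2$ for all $N$, so $H$ is finite. Hence the only
ergodic action of full multiplicity of a torsion free compact $p$-adic Lie
group is the action on $L^\infty(G)$.
\end{remark}

Let $k$ be a non-archimedean local field with residue characteristic $p$. Let
$\GG$ be a connected semisimple algebraic group over $k$, and let
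$\pi:\widetilde\GG\to\GG$ be its universal covering, that is, the central
isogeny with $\widetilde\GG$ simply connected.

\begin{theorem}\label{thm-local}
A compact open subgroup $U$ of $\GG(k)$ has an ergodic action on $R$ iff $\pi$
is inseparable. In particular, there is no such action if $k$ has
characteristic zero or if $\GG$ is simply connected.
\end{theorem}

\begin{remark}
The theorem applies to the groups $SL_1(D)$, where $D$ is a central division
algebra over $k$. These are the non-archimedean counterparts of the compact
simply connected simple Lie groups, and none of them acts ergodically on $R$.
We do not require actions to be faithful. The action constructed below in the
inseparable case factors through an abelian quotient.
\end{remark}

\pf The group $U$ is a compact subgroup of some $GL_m(k)$, so it is virtually
pro-$p$. In characteristic zero it is a $p$-adic Lie group and
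Corollary~\ref{padic} applies. Let $k$ have characteristic $p$.

Assume that $\pi$ is separable. Barnea and Larsen \cite{BL} proved that in this
case almost every pair of elements of $U$ generates an open subgroup. So $U$ is
finitely generated and Theorem~\ref{thm-frattini} applies.

Assume that $\pi$ is inseparable, and put $E=\pi(\widetilde\GG(k))$. The
morphism $\pi$ is finite, so it is proper on $k$-points and $E$ is closed. The
kernel $\mu$ of $\pi$ is a finite central subgroup scheme, and there is an exact
sequence of groups
$$
\widetilde\GG(k)\to\GG(k)\to H^1_{\rm fppf}(k,\mu).
$$
Hence $E$ is normal and $\GG(k)/E$ is abelian of finite exponent (cf.\
\cite[Chapter I, 2.3]{M}).

Let us check that $E$ has Haar measure zero. The differential of $\pi$ is
singular at every point. Let $d=\dim\GG$ and let $q$ be the order of the
residue field. In a compact chart, a ball of radius $q^{-n}$ is mapped into the
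$O(q^{-2n})$-neighbourhood of a piece of a hyperplane of diameter $O(q^{-n})$.
This neighbourhood has measure $O(q^{-n(d+1)})$, while $O(q^{nd})$ balls cover
the chart. So the image of the chart is null, and countably many charts cover
$\widetilde\GG(k)$.

Thus $U/(U\cap E)$ is an infinite compact abelian group of finite exponent. By
case b) of Section 3, the group $U$ acts ergodically on $R$. \epf

Finally, we answer question B for two more classes of profinite groups.

\begin{proposition}\label{classes}
Let $G$ be a profinite group.
\begin{enumerate}
\item[{\bf i)}] Let $G=\prod_pG_p$ be pronilpotent, with Sylow subgroups $G_p$.
Then $G$ acts ergodically on $R$ iff some $G_p$ is not finitely generated or
infinitely many $G_p$ are not procyclic.
\item[{\bf ii)}] If $G$ has no open prosolvable subgroup, then it acts
ergodically on $R$.
\end{enumerate}
\end{proposition}

\pf A pro-$p$ group which is not procyclic has the quotient $C_p^2$. So the
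condition in i) is sufficient by Section 3.

Conversely, let $G$ act ergodically on a factor $M$, and let $M_p$ be the fixed
algebra of $\prod_{l\ne p}G_l$. For an open normal subgroup $N$ write
$M^N=\Ind_H^G\End V$, where $H=\prod_pH_p$. The operators on $V$ which
represent elements of $H_p$ and $H_l$ commute up to scalars. These scalars form
a bicharacter of $H_p\times H_l$, which is trivial for $p\ne l$. Hence
$V=\bigotimes_pV_p$, and
$$
M^N=\bigotimes_p\Ind_{H_p}^{G_p}\End V_p=\bigotimes_p\,(M_p\cap M^N).
$$
So the algebras $M_p$ commute pairwise and generate $M$. In particular, each of
them is a factor with an ergodic action of $G_p$. If $G_p$ is finitely
generated, then $M_p$ is finite dimensional by Theorem~\ref{thm-frattini}. If
$G_p$ is procyclic, then $M_p$ is commutative, so $M_p=\C$. Thus $M$ is finite
dimensional when the condition in i) fails.

For ii) we use the following result of \cite{BCLP}, which depends on the
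classification of finite simple groups. A non-abelian minimal normal subgroup
of a finite group has an irreducible character of degree greater than one which
extends to the whole group. Let $N$ be an open normal subgroup of $G$. It is
not prosolvable. So there are open normal subgroups $L'\subset L\subset N$ of
$G$ such that $L/L'$ is a non-abelian minimal normal subgroup of $G/L'$. We get
a representation of $G$ of dimension greater than one which is irreducible on
$L$, and hence on $N$. By Proposition~\ref{producttype} the group $G$ is of
product type. \epf

\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

All the actions on $R$ constructed in Section 5 come from tensor products. Here
we exhibit a virtually pro-$7$ group which acts ergodically on $R$ and is not of
product type.

For $i\ge0$ let $\Gamma_i$ be the vector space over $\F_7$ with basis
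$e_{i,j}$, $-i\le j\le i$, and put $\Gamma=\bigoplus_i\Gamma_i$. Let $s$ be the
shift defined by $se_{i,j}=e_{i,j+1}$ for $j<i$ and $se_{i,i}=0$. We write
$s=t+u$, where $u$ sends $e_{i,-1}$ to $e_{i,0}$ and kills the other basis
vectors. Thus $u^2=0$. Consider the operators
\begin{equation}
a=(1+t)(1-t)^{-1},\qquad b=1+u,\qquad
c\,e_{i,j}=\left\{\begin{array}{ll}2e_{i,j},& j\ge0,\\ 4e_{i,j},& j<0.
\end{array}\right. \label{abc}
\end{equation}
The operators $a$ and $b$ are unitriangular, so they generate a pro-$7$
subgroup $P$ of $\prod_iGL(\Gamma_i)$. We have $c^3=1$, $cac^{-1}=a$ and
$cbc^{-1}=b^4$. Put
$$
K=P\rtimes\langle c\rangle,\qquad G=\widehat\Gamma\rtimes K.
$$

Define an alternating form on $\Gamma$ by
\begin{equation}
\langle e_{i,j},e_{i+1,-1-j}\rangle=-\langle e_{i+1,-1-j},e_{i,j}\rangle=(-1)^j,
\qquad -i\le j\le i, \label{form}
\end{equation}
the other pairs of basis vectors being orthogonal. The form is non-degenerate.
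Indeed, a vector whose last non-zero component lies in $\Gamma_i$ pairs
non-trivially with $\Gamma_{i+1}$.

Let us check that the form is $K$-invariant. For $x=e_{i,j}$ and
$y=e_{i+1,j'}$ both terms of
$$
\langle sx,y\rangle+\langle x,sy\rangle
$$
vanish unless $j+j'=-2$. In that case $j<i$ and $j'<i+1$, and the terms are
$(-1)^{j+1}$ and $(-1)^j$. Moreover, in that case $j=-1$ iff $j'=-1$. So each
of $t$ and $u$ is skew-adjoint, and $a$, $b$ preserve the form. So does $c$,
because exactly one of $j$ and $-1-j$ is negative and $2\cdot4=1$ in $\F_7$.

Put $\zeta=e^{2\pi\sqrt{-1}/7}$. The relations
$w_xw_y=\zeta^{\langle x,y\rangle}w_{x+y}$ define a toral action of
$\widehat\Gamma$ on $R$. It extends to $G$ if we let $g\in K$ act by
$w_x\mapsto w_{gx}$. Thus $G$ acts ergodically on $R$.

Now let $\Delta\ne0$ be a finite $K$-invariant subgroup of $\Gamma$. We claim
that
\begin{equation}
\dim\ker(c-2)|_\Delta>\dim\ker(c-4)|_\Delta. \label{excess}
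\end{equation}
The filtration of $\Gamma$ by the sums $\Gamma_0\oplus\dots\oplus\Gamma_i$
induces a filtration of $\Delta$ whose quotients are submodules of the
$\Gamma_i$. So it suffices to treat the case $\Delta\subset\Gamma_i$. Since
$t=(a-1)(a+1)^{-1}$ and $u=b-1$, the subspace $\Delta$ is invariant under the
Jordan block $s$. Hence it is spanned by the $e_{i,j}$ with $j\ge j_0$ for some
$j_0$. If $j_0\ge0$, the right side of \eqref{excess} is zero. If $j_0<0$, the
left side is $i+1$ and the right side is at most $i$. This proves the claim.

Finally, suppose that $G$ is of product type. The subgroup
$\widehat\Gamma\rtimes\Phi(P)$ is open and normal. By
Proposition~\ref{producttype} it is irreducible on some projective
representation $V$ of $G$ with $\dim V\ge2$. Applying
Proposition~\ref{nilpotent} to the action of $P$ on $(\End V)^{\widehat\Gamma}$,
we see that $\widehat\Gamma$ acts ergodically on $\End V$. The characters which
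occur form a finite non-zero $K$-invariant subgroup $\Delta\subset\Gamma$. The
commutator bicharacter of the corresponding unitaries is $K$-invariant. It is
non-degenerate, since $\End V$ has trivial center. Therefore it puts the two
eigenspaces of $c$ on $\Delta$ in duality, which contradicts \eqref{excess}.

\end{document}
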